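\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{R})}
\newcommand{\nn}{\mathsf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Last's intersection spectrum conjecture revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the distortion method of Katznelson--Ornstein \cite{KO} and Liu--Wang \cite{LW} from twist maps to one-frequency Schr\"odinger operators, and find the optimal regularity in Last's intersection spectrum conjecture. For every irrational frequency, the intersection spectra of the periodic approximants converge to the essential support of the absolutely continuous spectrum. The convergence holds almost everywhere for $C^{1+\eps}$ potentials and in measure for Lipschitz potentials. The first statement fails in $C^1$, and the second fails in $C^{1-\eps}$. We also prove the Schr\"odinger conjecture for all $C^{1+\eps}$ potentials and all irrational frequencies.
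\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T:=\R/\Z$, let $V:\T\to\R$ be continuous, and let $\alpha\in(0,1)$ be irrational, with convergents $p_k/q_k$. The operators
\[
(H_{\alpha,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad u\in\ell^2(\Z),
\]
are often studied through their periodic approximants. Following Avron, van Mouche and Simon \cite{AMS}, one considers the \emph{intersection spectra}
\[
S_k=S_k(V):=\bigcap_{x\in\T}\sigma(H_{p_k/q_k,x}).
\]
Last conjectured that these sets converge to the absolutely continuous spectrum of $H_{\alpha,x}$. After one-sided results of Last \cite{La} and Shamis \cite{Sh}, Jitomirskaya and Marx \cite{JM} proved the conjecture for analytic $V$. Their theorem uses a subsequence of the convergents when $\alpha$ is not Diophantine, and an argument of Avila \cite[Section 1.1]{JM} gives the full sequence. They report an unpublished variant of Last for $C^1$ potentials and a dense $G_\delta$ set of frequencies, and they ask whether analyticity can be relaxed without restricting the frequency.

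The proof in \cite{JM} rests on the \emph{Schr\"odinger conjecture}, which asserts that generalized eigenfunctions are bounded at almost every energy in the essential support of the absolutely continuous spectrum. This is false for general ergodic potentials \cite{Av}. In the present setting it was proved by Avila and Krikorian \cite{AK1} for smooth $V$ and almost every $\alpha$ (see also \cite{FK}), and by Avila, Fayad and Krikorian \cite{AFK} for analytic $V$ and every irrational $\alpha$. Cheng, Ge, You and Zhou \cite{CGYZ} extended both conjectures to Gevrey classes; see also Zhao \cite{Zh}. The work closest to ours is that of Argentieri and Fayad \cite{AF}, who obtained conjugacy to rotations for all irrational frequencies in $C^\infty$ and in sufficiently high finite smoothness, with spectral applications. To our knowledge, no result covering all frequencies was available near $C^1$, and no counterexample to Last's conjecture was known. The purpose of this paper is to locate the threshold.

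For an energy $E$, put
\[
A(x):=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad A_n(x):=A(x+(n-1)\alpha)\cdots A(x),
\]
\[
L(E):=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx,\qquad Z=Z(V):=\{E\in\R:L(E)=0\}.
\]
By Kotani theory \cite{Ko,Si}, $Z$ is the essential support of the absolutely continuous spectrum. Its essential closure is the closed set $\Sigma_{\rm ac}$. The two agree up to a null set when $L$ is continuous, as it is for analytic $V$. In general we state the conjecture with $Z$, since by Lemma \ref{usc} a limit of the sets $S_k$ cannot be larger. We write $|\cdot|$ for Lebesgue measure.

\begin{Theorem}\label{T1}
Let $\alpha$ be any irrational number.
\begin{enumerate}
\item If $V\in C^{1+\eps}(\T)$ for some $\eps\in(0,1)$, then $\mathbf 1_{S_k}\to\mathbf 1_Z$ almost everywhere.
\item If $V$ is Lipschitz, then $|S_k\triangle Z|\to0$. In particular $|S_k|\to|Z|$, and $\mathbf 1_{S_k}\to\mathbf 1_Z$ almost everywhere along a subsequence.
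\end{enumerate}
\end{Theorem}

Both regularity assumptions are optimal in the H\"older scale. Consider the condition
\begin{equation}\label{arith}
\text{there is an infinite set $\mathcal K\subset\mathbb N$ such that }\sup_{k\in\mathcal K}q_{k+s}/q_k<\infty\text{ for every }s\ge1.
\end{equation}
It holds for every $\alpha$ of constant type. It also holds for almost every $\alpha$, since almost every continued fraction contains arbitrarily long strings of ones.

\begin{Theorem}\label{T2}
Let $\alpha$ satisfy \eqref{arith}.
\begin{enumerate}
\item There is $V\in C^1(\T)$ such that $|Z|\ge3$, while almost every $E$ lies outside $S_k$ for infinitely many $k$.
\item There is $V\in\bigcap_{r<1}C^r(\T)$ such that $|Z|\ge3$ and $\liminf_k|S_k|=0$.
\end{enumerate}
\end{Theorem}

The main step is the Schr\"odinger conjecture in $C^{1+\eps}$. No smallness of $V$ is assumed.

\begin{Theorem}\label{T3}
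Let $\alpha$ be any irrational number and $V\in C^{1+\eps}(\T)$. For almost every $E\in Z$ there is a continuous $B:\T\to\SL$ with $B(x+\alpha)^{-1}A(x)B(x)\in\mathrm{SO}(2)$. For such $E$ and every $x$, all solutions of $H_{\alpha,x}u=Eu$ are bounded. Moreover, $|Z(U)\triangle Z(V)|\to0$ as $U\to V$ in $C^{1+\eps}$.
\end{Theorem}

We do not decide whether the exponent $1$ is also the threshold for boundedness of solutions.

\vspace{1em}

\noindent\textbf{Strategy of the proofs.} Liu and Wang \cite{LW}, developing \cite{KO}, show that an Aubry--Mather set which resembles an invariant circle at one scale does so at all finer scales. They control the expansion of chords by their distortion, through a Denjoy inequality. The distortion in turn decays exponentially, because cutting an orbit into shorter blocks gives a quadratic recursion \cite[Section 4]{LW}.

We use the same scheme. A chord is now a pair of nearby phases $x,y$, and its distortion is $A_n(x)^{-1}A_n(y)$. A number $\eta_k$ measures the distortion over $q_k$ steps. If $\eta_k$ is small and $A_{q_k}$ is elliptic, the cocycle stays bounded for $q_{k+1}$ steps, however large $q_{k+1}/q_k$ is (Lemma \ref{next}). Blocks and a Denjoy argument for the trace give a quadratic recursion for $\eta_k$ (Lemma \ref{quad}). No conjugacy equation is solved along the way, so no derivatives are lost. The outcome is a criterion to be checked at a single scale (Proposition \ref{crit}). The use of the fixed points of $A_{q_k}$ goes back to \cite{FK,AFK}.

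In Section 4 we verify the criterion for almost every $E\in Z$. That step adapts the analysis of Avila and Krikorian \cite{AK1,AK2} near a typical phase, including their use of the degree. In Section 5 we add perturbations of size $1/q_k$ that oscillate at frequency $q_k$. They push a definite proportion of energies out of $S_k$, while the criterion shows that they barely change $Z$.

\section{Transfer matrices with frequency $\alpha$}

We write $u\lesssim v$ for $u\le Cv$, and $u\sim v$ for $u\lesssim v\lesssim u$. Put $\delta_k:=q_k\alpha-p_k$. We have
\begin{equation}\label{cf}
\frac1{2q_{k+1}}<|\delta_k|<\frac1{q_{k+1}},\qquad q_{k+2}\ge2q_k,\qquad|q_k\delta_{k-1}-q_{k-1}\delta_k|=1.
\end{equation}
Comparison with the rotation by $p_k/q_k$ shows that, for any $x_*$,
\begin{equation}\label{cover}
\T=\{y+j\alpha:\ |y-x_*|\le2/q_k,\ 0\le j<q_k\}.
\end{equation}
Let $P_k:=A_{q_k}$, and let $\hat P_k$ be the same product with $\alpha$ replaced by $p_k/q_k$. The function $\tr\hat P_k$ has period $1/q_k$, and $E\in S_k$ if and only if $|\tr\hat P_k(x)|\le2$ for all $x$.

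\subsection{Adapted norms}
The group $\SL$ acts on the upper half-plane $\HH$ and preserves the hyperbolic distance $d$. For $z\in\HH$ choose $B\in\SL$ with $Bi=z$, and set
\[
|X|_z:=\|B^{-1}XB\|,\qquad J_z:=B\begin{pmatrix}0&-1\\1&0\end{pmatrix}B^{-1}=\frac1{\im z}\begin{pmatrix}\operatorname{Re}z&-|z|^2\\1&-\operatorname{Re}z\end{pmatrix},
\]
where $\|\cdot\|$ is the operator norm. For $g\in\SL$,
\[
|gXg^{-1}|_{gz}=|X|_z,\qquad|X|_z\le e^{d(z,z')}|X|_{z'},\qquad|g|_z=e^{d(gz,z)/2}.
\]
A traceless real matrix splits as $X=\beta J_z+X^\perp$, where $X^\perp$ anticommutes with $J_z$.

Suppose $|\tr g|\le2-\kappa$ with $\kappa>0$. Then $g$ has a unique fixed point $z\in\HH$, and $g=\exp(\phi J_z)$ with $\sin^2\phi\ge\kappa/2$. Hence
\begin{equation}\label{perp}
g^{-1}X^\perp g=g^{-2}X^\perp,\qquad|(g^{-2}-I)^{-1}|_z\le\kappa^{-1/2}.
\end{equation}
The identity $\sinh\frac12d(gz',z')=|\sin\phi|\sinh d(z,z')$ gives
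\begin{equation}\label{fix}
d(z,z')\lesssim\kappa^{-1}d(gz',z')\qquad\text{whenever }d(gz',z')\le1.
\end{equation}

\subsection{Chords}
Let $\nn:=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $\nn_j(x):=A_j(x)^{-1}\nn A_j(x)$. If $\tilde A_n$ is obtained from $A_n(x)$ by replacing each $V(x+j\alpha)$ with $V(x+j\alpha)+v_j$, then by induction
\begin{equation}\label{var}
A_n(x)^{-1}\tilde A_n=(I+v_{n-1}\nn_{n-1}(x))\cdots(I+v_0\nn_0(x)).
\end{equation}
The distortion of the chord $(x,y)$ and its infinitesimal version are
\[
G_n(x,y):=A_n(x)^{-1}A_n(y),\qquad\xi_n(x):=A_n(x)^{-1}A_n'(x)=\sum_{j<n}V'(x+j\alpha)\nn_j(x).
\]
They satisfy $\partial_yG_n=G_n\xi_n(y)$ and
\begin{gather}
\xi_{n+m}(x)=\xi_n(x)+A_n(x)^{-1}\xi_m(x+n\alpha)A_n(x),\label{coc}\\
\xi_n(y)=\sum_{j<n}V'(y+j\alpha)\,G_j(x,y)^{-1}\nn_j(x)G_j(x,y).\label{move}
\end{gather}
Factoring $A_{q_k+j}(x)$ in two ways gives
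\begin{equation}\label{comm}
P_k(x+j\alpha)=A_j(x)\,G_j(x,x+\delta_k)P_k(x)\,A_j(x)^{-1}.
\end{equation}

\begin{Lemma}\label{prod}
Let $X_j,Y_j$ be matrices with $\sum_{j<N}(\|X_j\|+\|Y_j\|)\le K$ and $\|\sum_{j<n}(X_j-Y_j)\|\le\eta$ for all $n\le N$. Then the products $\prod_{j<n}(I+X_j)$ and $\prod_{j<n}(I+Y_j)$, ordered as in \eqref{var}, differ by at most $C_K\eta$ for all $n\le N$.
\end{Lemma}

\begin{proof}
The difference is $\sum_{j<n}\prod_{j<i<n}(I+X_i)\,(X_j-Y_j)\prod_{i<j}(I+Y_i)$. As functions of $j$, both products are bounded by $e^K$ and have total variation at most $Ke^K$. Sum by parts.
\end{proof}

\subsection{Estimates in the energy}
We use standard facts on Weyl functions, periodic operators and the Thouless formula; see \cite{Te}. For a bounded real potential $(v_n)$ and $0<h\le1$, let $m_n$ be the $(n,n)$ entry of the resolvent at $E+ih$ of the operator restricted to $[n,\infty)$. The solution decaying at $+\infty$ satisfies $u_n=-m_nu_{n-1}$, and $m_n^{-1}=v_n-E-ih-m_{n+1}$. With $y_n:=\im m_n>0$, this gives
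\begin{equation}\label{weyl}
|m_n|^{-2}=(y_{n+1}+h)/y_n,\qquad y_ny_{n+1}\le1.
\end{equation}
For real $t$ we also have
\begin{equation}\label{log}
\log\frac{|E+ih-t|}{|E-t|}\ge0,\qquad\int_\R\log\frac{|E+ih-t|}{|E-t|}\,dE=\pi h.
\end{equation}
The next bound is in the spirit of \cite{DS} and of the level set estimates in \cite{JM}.

\begin{Lemma}\label{level}
Let $\Delta(E)$ be the trace of the transfer matrix of arbitrary real numbers $v_1,\dots,v_q$. For $0<\kappa\le10^{-3}$, the set where $\big||\Delta|-2\big|\le\kappa$ has measure at most $48\pi\sqrt\kappa$.
\end{Lemma}

\begin{proof}
Extend $v$ periodically. The polynomial $f:=\Delta^2-4$ has degree $2q$ and real zeros. Put $t:=24\sqrt\kappa\le1$ and $h:=t/q$. Let $\lambda$ be the expanding eigenvalue of the transfer matrix at $E+ih$. By \eqref{weyl}, at least $q$ of the numbers $y_1,\dots,y_{2q}$ are at most $1$, and so
\[
|\lambda|^4=\prod_{n=1}^{2q}|m_n|^{-2}=\prod_{n=1}^{2q}(1+h/y_n)\ge(1+h)^q\ge1+t.
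\]
Thus $|f(E+ih)|=|\lambda-\lambda^{-1}|^2\ge t^2/36=16\kappa$. On the set in question $|f(E)|\le5\kappa$, so $\log|f(E+ih)/f(E)|\ge1$ there. By \eqref{log}, this function is nonnegative on $\R$ and has integral $2\pi t$.
\end{proof}

Part (1) of the following lemma is essentially \cite[Lemma 1]{AD}. Part (2) is due to Shamis \cite{Sh} for analytic $V$.

\begin{Lemma}\label{usc}
\begin{enumerate}
\item If $U\to V$ uniformly, then $|Z(U)\setminus Z(V)|\to0$, and $|S_k(U)\setminus S_k(V)|\to0$ for each fixed $k$.
\item If $V$ is H\"older continuous, almost every $E\notin Z$ lies in only finitely many $S_k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
All these sets lie in a fixed bounded interval. For any frequency, rational or not, $L(E+ih)=-\int\log|m_1|\,dx$, and $L$ is the logarithmic potential of a probability measure on $\R$. By \eqref{log}, $L(E+ih)-L(E)$ is nonnegative and has integral $\pi h$.

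Put $v_n=V(x+n\alpha)$. Let hats refer to a second frequency and potential such that $|\hat v_n-v_n|\le\theta n$ for all $n\ge1$ and all $x$, with $\theta\le1$. Let $u$ be the half-line resolvent applied to the first basis vector $e_1$. Then $\|u\|\le h^{-1}$. The sequence $(nu_n)$ is the resolvent applied to $e_1+(u_{n+1}-u_{n-1})_n$, with $u_0=0$, so its norm is at most $3h^{-2}$. The resolvent identity gives
\[
|m_1-\hat m_1|=\Big|\sum_nu_n(\hat v_n-v_n)\hat u_n\Big|\le3\theta h^{-3}.
\]
Since $|m_1|,|\hat m_1|\gtrsim h$, we get $L(E)\le L(E+ih)\le\hat L(E+ih)+C\theta h^{-4}$. Integrating over $\{\hat L=0\}$ with $h=\theta^{1/5}$ yields
\[
\int_{\{\hat L=0\}}L(E)\,dE\lesssim\theta^{1/5}.
\]
For (1), take $\theta=\|U-V\|_\infty$. The claim about $S_k$ holds because $E\notin S_k(V)$ is an open condition on $V$. For (2), take the frequency $p_k/q_k$ and $\theta=Cq_k^{-2r}$, where $r\le1$ is a H\"older exponent of $V$. Then $\hat L=0$ on $S_k$, so $\int L\sum_k\mathbf 1_{S_k}\,dE<\infty$.
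\end{proof}

Finally, we quote Kotani's theorem \cite{Ko,Si,DS} on $L^2$ conjugacy to rotations, in the form used in \cite{AK1}.

\begin{Proposition}\label{kot}
For almost every $E\in Z$ there is a measurable $\zeta:\T\to\HH$ such that $A(x)\zeta(x)=\zeta(x+\alpha)$ almost everywhere and $\int_\T e^{d(\zeta(x),i)}dx<\infty$.
\end{Proposition}

\section{A criterion for the existence of an invariant section}

In this section $V\in C^{1+\eps}(\T)$. Given $k_0\ge1$ and $0<\gamma\le10^{-4}$, put $\kappa_k:=\gamma(k-k_0+1)^{-4}$ and
\[
\mathcal N_V(k_0,\gamma):=\big\{E:\ \big||\tr P_k(0)|-2\big|>2\kappa_k\ \text{ for all }k\ge k_0\big\}.
\]
By Lemma \ref{level}, there is an absolute constant $C$ with
\begin{equation}\label{meas}
|\R\setminus\mathcal N_V(k_0,\gamma)|\le C\sqrt\gamma.
\end{equation}

\begin{Definition}\label{flat}
The pair $(V,E)$ is \emph{$(K,\eta)$-flat at scale $k$} if there are $x_*\in\T$ and $\zeta_*\in\HH$ such that, with $q=q_k$,
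\begin{itemize}
\item[(F1)] $|V'|\le K$ and $|V'(x)-V'(y)|\le K(q|x-y|)^\eps$ for all $x,y$;
\item[(F2)] $\sum_{j<2q}|\nn_j(x_*)|_{\zeta_*}\le Kq$;
\item[(F3)] $|\xi_n(y)|_{\zeta_*}\le\eta q$ for $n\le2q$ and $|y-x_*|\le3/q$;
\item[(F4)] $d(P_k(x_*)\zeta_*,\zeta_*)\le\eta$.
\end{itemize}
\end{Definition}

\begin{Proposition}[Criterion]\label{crit}
There is $\eta_*=\eta_*(K,\gamma,\eps)>0$ with the following property. Suppose that $(V,E)$ is $(K,\eta_*)$-flat at scale $k_0$ and $E\in\mathcal N_V(k_0,\gamma)$. Then $\|\tr P_k\|_\infty\le2-\kappa_k$ for all $k\ge k_0$, and
\begin{itemize}
\item[(R1)] there is a continuous $z:\T\to\HH$ with $A(x)z(x)=z(x+\alpha)$;
\item[(R2)] $\max_{n\le q_k}\|\xi_n\|_\infty=O(2^{-\eps k/20}q_k)$ as $k\to\infty$.
\end{itemize}
\end{Proposition}

Property (R1) makes the matrices $A_n(x)$ uniformly bounded, so it implies $E\in Z$.

For the rest of the section, $E\in\mathcal N_V(k_0,\gamma)$, implicit constants depend only on $K$, and $c_0$ is a small absolute constant. Call a scale $k\ge k_0$ \emph{elliptic} if $\|\tr P_k\|_\infty\le2-\kappa_k$. In that case let $z_k(x)$ be the fixed point of $P_k(x)$, which is $C^1$ in $x$, and put
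\begin{equation}\label{eta}
\eta_k:=\frac1{q_k}\max_{n\le q_k}\max_{x\in\T}|\xi_n(x)|_{z_k(x)}.
\end{equation}

\subsection{The initial scale}

\begin{Lemma}\label{ell}
Let $k\ge k_0$, $q=q_k$ and $N\ge q$. Suppose that $|\xi_n(y)|_{\zeta_*}\le\eta q$ for $n\le N$ and $|y-x_*|\le3/q$, and that {\rm(F4)} holds. If $\eta/\kappa_k$ is below a small absolute constant, then the scale $k$ is elliptic and
\[
d\big(z_k(y+j\alpha),A_j(y)\zeta_*\big)\lesssim\eta/\kappa_k\qquad(|y-x_*|\le2/q,\ 0\le j\le N).
\]
\end{Lemma}

\begin{proof}
By Gronwall's inequality, $|G_n(y,y')-I|_{\zeta_*}\lesssim\eta$ for $n\le N$ and $y,y'$ within $3/q$ of $x_*$. By \eqref{comm},
\[
P_k(y+j\alpha)=A_j(y)\,g\,A_j(y)^{-1},\qquad g:=G_j(y,y+\delta_k)P_k(x_*)G_q(x_*,y).
\]
Here $|g-P_k(x_*)|_{\zeta_*}\lesssim\eta$ and $|g|_{\zeta_*}\le1+C\eta$. By \eqref{cover}, $\tr P_k$ has oscillation $\lesssim\eta$ on $\T$, and $|\tr P_k|\le2+C\eta$. Since $E\in\mathcal N_V(k_0,\gamma)$, this forces $|\tr P_k(0)|<2-2\kappa_k$. Hence the scale is elliptic. The last claim follows from \eqref{fix} applied to $g$ and $\zeta_*$.
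\end{proof}

Assume that $(V,E)$ is $(K,\eta_*)$-flat at scale $k_0$, with $\eta_*/\gamma$ small. Lemma \ref{ell} with $N=2q_{k_0}$ shows that this scale is elliptic and that $z_{k_0}(y+j\alpha)$ is within distance $1$ of $A_j(y)\zeta_*$. Therefore
\[
|\xi_n(y+j\alpha)|_{z_{k_0}(y+j\alpha)}\lesssim|\xi_{n+j}(y)-\xi_j(y)|_{\zeta_*},\qquad|\nn|_{z_{k_0}(y+j\alpha)}\lesssim|\nn_j(y)|_{\zeta_*}\lesssim|\nn_j(x_*)|_{\zeta_*}.
\]
Together with \eqref{cover}, (F2) and (F3), this gives
\begin{equation}\label{init}
\eta_{k_0}\lesssim\eta_*,\qquad\sum_{j<n}|\nn|_{z_{k_0}(x+j\alpha)}\lesssim n\quad(x\in\T,\ n\ge q_{k_0}).
\end{equation}

\subsection{Passing to the next scale}

\begin{Lemma}\label{next}
Suppose the scale $k$ is elliptic and $\eta_k\le c_0\kappa_k^2$. Then
\begin{gather}
d(z_k(x),z_k(y))\lesssim\kappa_k^{-1}\eta_kq_k|x-y|,\label{speed}\\
d\big(A_n(x)z_k(x),z_k(x+n\alpha)\big)\lesssim\eta_k/\kappa_k\qquad(0\le n\le q_{k+1}).\label{inv}
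\end{gather}
Moreover the scale $k+1$ is elliptic, $d(z_{k+1}(x),z_k(x))\lesssim\eta_k/\kappa_k^2$, and $\eta_{k+1}\lesssim\eta_k$.
\end{Lemma}

\begin{proof}
As $y\to x$, the matrix $P_k(y)$ moves $z_k(x)$ by
\[
2\log|G_{q_k}(x,y)|_{z_k(x)}\le2\eta_kq_k|x-y|+o(|x-y|).
\]
So \eqref{fix} bounds the speed of $z_k$, which gives \eqref{speed}. In particular, the norms at $z_k(x)$ and $z_k(y)$ are comparable when $|x-y|\le3/q_k$.

For $j\le q_k$, Gronwall's inequality now gives $|G_j(x,x+\delta_k)-I|_{z_k(x)}\lesssim\eta_kq_k/q_{k+1}$. By \eqref{comm}, $P_k(x+j\alpha)$ moves $A_j(x)z_k(x)$ by $\lesssim\eta_kq_k/q_{k+1}$. Thus, by \eqref{fix},
\[
d\big(A_j(x)z_k(x),z_k(x+j\alpha)\big)\lesssim\frac{\eta_k}{\kappa_k}\cdot\frac{q_k}{q_{k+1}}\qquad(j\le q_k).
\]
An orbit of length $n\le q_{k+1}$ consists of at most $2q_{k+1}/q_k$ such pieces. This proves \eqref{inv}. By \eqref{coc}, it also gives $|\xi_n(x)|_{z_k(x)}\lesssim\eta_kq_{k+1}$ for $n\le q_{k+1}$.

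By \eqref{speed} and \eqref{inv}, $P_{k+1}(x)$ moves $z_k(x)$ by $\lesssim\eta_k/\kappa_k$. Since $\kappa_{k+1}\ge\kappa_k/16$, Lemma \ref{ell} applies at scale $k+1$ with arbitrary $x_*$, with $\zeta_*=z_k(x_*)$, $N=q_{k+1}$ and $\eta=C\eta_k/\kappa_k$. It gives ellipticity and the bound on $d(z_{k+1},z_k)$. The bound on $\eta_{k+1}$ follows.
\end{proof}

\subsection{Decay of the distortions}
The key estimate is the following.

\begin{Lemma}\label{quad}
Assume {\rm(F1)} at scale $k_0$ and \eqref{init}. Suppose that the scales $k_0,\dots,k$ are elliptic and $\sum_{k_0\le i<k}\eta_i/\kappa_i^2\le c_0$. Then for $k_0\le l\le m<k$,
\[
\eta_k\lesssim\frac1{\kappa_m}\Big(\omega+\frac{q_m}{q_k}\Big),\qquad\text{where }\ \omega:=\eta_l^2+\frac{q_l}{q_m}+\Big(\frac{q_{k_0}}{q_m}\Big)^\eps.
\]
\end{Lemma}

We first deduce the criterion from it.

\begin{proof}[Proof of Proposition \ref{crit}]
Write $k=k_0+i$. We show by induction that every scale $k\ge k_0$ is elliptic and that
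\begin{equation}\label{ind}
\eta_k\le2^{-\eps\max(i,i_0)/20}.
\end{equation}
Here $i_0=i_0(K,\gamma,\eps)\ge6$ is large. In particular, we require the right-hand sides of \eqref{ind}, divided by $\kappa_k^2$, to have sum at most $c_0$.

For $i\le i_0$, \eqref{init} and Lemma \ref{next} give ellipticity and $\eta_k\le C^{i+1}\eta_*$. So \eqref{ind} holds in this range once $\eta_*$ is small.

Let $i>i_0$, and assume the claim for smaller $i$. The scale $k$ is elliptic by Lemma \ref{next}. Apply Lemma \ref{quad} with $l=k_0+\lceil2i/3\rceil$ and $m=k_0+\lceil5i/6\rceil$. We have $\eta_l^2\le2^{-\eps i/15}$. By \eqref{cf}, the ratios $q_l/q_m$, $q_{k_0}/q_m$ and $q_m/q_k$ are $\lesssim2^{-i/12}$. Hence
\[
\eta_k\lesssim\gamma^{-1}(i+1)^42^{-\eps i/15},
\]
which implies \eqref{ind} if $i_0$ is large enough.

By Lemma \ref{next}, $z_k$ converges uniformly to a continuous $z$. Then \eqref{inv} with $n=1$ gives (R1), and \eqref{ind} gives (R2).
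\end{proof}

\subsection{Proof of Lemma \ref{quad}}
Put $q:=q_m$, $P:=P_m$, $\delta:=\delta_m$, $\kappa:=\kappa_m$ and $|\cdot|_x:=|\cdot|_{z_{k_0}(x)}$. We show that $\xi_q$ is nearly constant along chords, that its $J$-component is small, and that its other component telescopes.

By Lemma \ref{next}, the sections $z_{k_0},\dots,z_k$ stay at bounded distance from each other. Using \eqref{inv} at scale $k-1$ and \eqref{speed} at scale $k_0$, we get
\begin{equation}\label{equiv}
|A_n(x)^{-1}XA_n(x)|_x\sim|X|_{x+n\alpha}\quad(n\le q_k),\qquad|X|_x\sim|X|_y\quad(|x-y|\le2/q).
\end{equation}
Let $|x-y|\le2/q$ and $G_n=G_n(x,y)$. From \eqref{coc}, \eqref{equiv} and Gronwall's inequality,
\begin{equation}\label{rough}
|\xi_n(x)|_x\lesssim\eta_lq,\quad|G_n-I|_x\lesssim\eta_l\quad(n\le q),\qquad|G_n-I|_x\lesssim q_l/q\quad(n\le q_l).
\end{equation}

\medskip
\noindent\textbf{Claim 1.} \emph{$|\xi_n(y)-\xi_n(x)|_x\lesssim\omega q$ for $n\le q$.}

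For $n\le q_l$, the formula \eqref{move}, together with (F1), \eqref{init} and \eqref{rough}, gives
\begin{equation}\label{short}
|\xi_n(y)-\xi_n(x)|_x\lesssim q_l\big((q_{k_0}/q)^\eps+q_l/q\big).
\end{equation}
For $n\le q$, cut $[0,n)$ into at most $2q/q_l$ blocks $[t,t+n_t)$ with $n_t\le q_l$. Then
\[
\xi_n(y)=\sum_tG_t^{-1}A_t(x)^{-1}\xi_{n_t}(y+t\alpha)A_t(x)G_t.
\]
Deleting the factors $G_t^{\pm1}$ changes each term by $\lesssim\eta_l\cdot\eta_lq_l$. Replacing $y$ by $x$ then changes it by at most a constant times the right-hand side of \eqref{short}. The resulting sum is $\xi_n(x)$, which proves the claim.

\medskip
\noindent\textbf{Claim 2.} \emph{The function $\tau:=\tr P$ satisfies $|\tau'|\lesssim\omega q$ on $\T$.}

We have $\tau'(y)=\tr(P(x)G_q\xi_q(y))$ and $|P(x)|_x\lesssim1$. So Claim 1 and \eqref{rough} give $|\tau'(y)-\tau'(x)|\lesssim\omega q$.

Next fix $j<q$ and put $D(x):=G_j(x,x+\delta)$. Then $|D-I|_x\lesssim\eta_l$, and
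\[
D'=D\,\xi_j(x+\delta)-\xi_j(x)\,D
\]
has norm $\lesssim\omega q$, again by Claim 1 and \eqref{rough}. By \eqref{comm}, $\tau(x+j\alpha)=\tr(D(x)P(x))$. Differentiating gives $|\tau'(x+j\alpha)-\tau'(x)|\lesssim\omega q$. The claim follows from \eqref{cover}, with $x_*$ a critical point of $\tau$.

\medskip
\noindent\textbf{Claim 3.} \emph{With $b:=(P^{-2}-I)^{-1}\xi_q$, we have}
\[
\big|\xi_q(x)-P(x)^{-1}b(x+\delta)P(x)+b(x)\big|_x\lesssim\omega q/\kappa.
\]

Write $J=J_{z_m(x)}$, $P(x)=\exp(\phi J)$ and $\xi_q(x)=\beta J+\xi^\perp$. Then $\tau'(x)=-2\beta\sin\phi$, so $|\beta|\lesssim\omega q/\kappa$ by Claim 2. By \eqref{perp}, $P^{-1}bP-b=\xi^\perp$ at $x$. Finally, \eqref{perp}, \eqref{rough} and Claim 1 give
\[
|b(x+\delta)-b(x)|_x\lesssim\kappa^{-1/2}\omega q+\kappa^{-1}\eta_l\cdot\eta_lq\lesssim\omega q/\kappa.
\]
This proves the claim.

\medskip
Now let $n\le q_k$, and write $n=Nq+n'$ with $0\le n'<q$. Insert Claim 3 into
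\[
\xi_{Nq}(x)=\sum_{i<N}A_{iq}(x)^{-1}\xi_q(x+i\delta)A_{iq}(x).
\]
The terms containing $b$ telescope, and $|b|_x\lesssim q/\kappa$. The last $n'$ steps contribute $\lesssim q$. Hence $|\xi_n(x)|_x\lesssim(q+\omega q_k)/\kappa$, which proves Lemma \ref{quad}.\qed

\section{Verification of the criterion for almost every energy}

From now on, the symbols $O$ and $o$ may depend on $V$ and $E$.

\subsection{Distortions near a typical phase}
For Lipschitz $V$, the functions $\xi_n$ and
\[
\rho_k(x):=\sup_{|t|\le3/q_k}|V(x+t)-V(x)-tV'(x)|
\]
are defined almost everywhere.

\begin{Lemma}\label{typ}
Let $V$ be Lipschitz, and let $E$ and $\zeta$ be as in Proposition \ref{kot}. Every infinite set of indices contains a sequence $k\to\infty$ for which there is $x_*$ such that, with $\zeta_*=\zeta(x_*)$,
\begin{enumerate}
\item $\sum_{j<n}\|\nn_j(x_*)\|=O(n)$ and $\xi_n(x_*)=o(n)$ as $n\to\infty$;
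\item $\sum_{j<2q_k}\rho_k(x_*+j\alpha)\|\nn_j(x_*)\|\to0$;
\item $P_k(x_*)\zeta_*\to\zeta_*$;
\item $G_n(x_*,y)\to I$, uniformly for $n\le2q_k$ and $|y-x_*|\le3/q_k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $w(x):=|\nn|_{\zeta(x)}$ is integrable, and $|\nn_j(x)|_{\zeta(x)}=w(x+j\alpha)$. So Birkhoff's theorem gives the first half of (1) almost everywhere.

Choose a measurable $B$ with $B(x)i=\zeta(x)$. The map $(x,g)\mapsto(x+\alpha,B(x+\alpha)^{-1}A(x)B(x)g)$ preserves Haar measure on $\T\times\mathrm{SO}(2)$. Apply Birkhoff's theorem to the integrable function $g^{-1}B(x)^{-1}\xi_1(x)B(x)g$. It shows that $\Xi(x):=\lim\xi_n(x)/n$ exists almost everywhere. By \eqref{coc}, $\Xi(x+\alpha)=A(x)\Xi(x)A(x)^{-1}$.

By dominated convergence, $\int q_k\rho_kw\,dx\to0$. Also, translation is continuous in measure. So, along a subsequence and for almost every $x_*$, (2) holds and the values of $(\zeta,\Xi)$ at $x_*+\delta_k$ and at $x_*+\delta_{k-1}$ tend to the value $(\zeta_*,\Xi_*)$ at $x_*$. Fix such a typical $x_*$. Then (3) holds. Along a further subsequence, $P_k(x_*)\to R$ and $P_{k-1}(x_*)\to R'$, where $R$ and $R'$ fix $\zeta_*$ and commute with $\Xi_*$.

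Apply \eqref{var} and Lemma \ref{prod} with $X_j=(V(y+j\alpha)-V(x_*+j\alpha))\nn_j(x_*)$ and $Y_j=(y-x_*)\Xi_*$. By (2), the partial sums of $X_j-Y_j$ equal $(y-x_*)(\xi_n(x_*)-n\Xi_*)+o(1)=o(1)$. Hence, uniformly in the range of (4),
\begin{equation}\label{exp}
G_n(x_*,y)=\exp(n(y-x_*)\Xi_*)+o(1).
\end{equation}

It remains to show that $\Xi_*=0$. The map $A$ factors through $V(x)\in\R$, so it lifts to a map from $\T$ to the universal cover of $\SL$. We form all products in the cover. By continuity in $y$, starting from $y=x_*$, the approximation \eqref{exp} holds there too. Factoring $A_{q_k+q_{k-1}}(x_*)$ in two ways gives
\[
P_{k-1}(x_*)\,G_{q_{k-1}}(x_*,x_*+\delta_k)\,P_k(x_*)=P_k(x_*)\,G_{q_k}(x_*,x_*+\delta_{k-1})\,P_{k-1}(x_*).
\]
This identity is unchanged if $P_k(x_*)$ and $P_{k-1}(x_*)$ are multiplied by central elements. So we may assume that they converge to lifts of $R$ and $R'$. These lifts lie in the one-parameter group generated by $J_{\zeta_*}$. They therefore commute with each other, and they also commute with every $\exp(t\Xi_*)$. Passing to a limit and using the last identity in \eqref{cf}, we find that $\exp(\Xi_*)$ is the identity of the cover. The cover has no nontrivial compact subgroup, so $\Xi_*=0$.
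\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Let $V\in C^{1+\eps}$. Call $E$ \emph{regular} if it satisfies (R1), (R2) and
\begin{itemize}
\item[(R3)] for some $\gamma>0$, $\|\tr P_k\|_\infty\le2-\gamma k^{-4}$ for all large $k$, and $\|\tr P_k\|_\infty\le2-\gamma$ for infinitely many $k$.
\end{itemize}

By \eqref{meas} and Fatou's lemma, the energies that lie in $\mathcal N_V(k,\gamma)$ for only finitely many $k$ have measure at most $C\sqrt\gamma$. So for almost every $E\in Z$, Proposition \ref{kot} applies and there is $\gamma$ with $E\in\mathcal N_V(k,\gamma)$ for infinitely many $k$. Apply Lemma \ref{typ} to these indices. Conditions (F1) and (F2) hold with a fixed $K$, and (F4) holds with $\eta\to0$. By \eqref{move} and the continuity of $V'$,
\[
\xi_n(y)=\xi_n(x_*)+o(q_k)=o(q_k)\qquad(n\le2q_k,\ |y-x_*|\le3/q_k).
\]
So (F3) also holds with $\eta\to0$. Thus Proposition \ref{crit} applies at infinitely many initial scales, and \emph{almost every $E\in Z$ is regular}. The upper triangular $B(x)$ with positive diagonal and $B(x)i=z(x)$ is the required conjugacy.

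For regular $E$, the identity \eqref{coc}, the boundedness of $A_n$ and (R2) give
\begin{equation}\label{small}
\|\xi_n\|_\infty=o(n).
\end{equation}
We state the stability of $Z$ in a form that also serves in Section 5.

\begin{Lemma}\label{stab}
Let $V,U_\nu\in C^{1+\eps}$ with $U_\nu\to V$ uniformly, and let $k(\nu,s)\ge1$ be integers. Suppose that for each regular energy $E$ of $V$ there is $K$ with the following property. For each $\eta>0$ and each sufficiently large $s$, the pair $(U_\nu,E)$ is $(K,\eta)$-flat at scale $k(\nu,s)$ for all large $\nu$. Then $|Z(U_\nu)\triangle Z(V)|\to0$.
\end{Lemma}

\begin{proof}
Fix $\gamma$, and let $\mathcal B_{\nu,s}:=(Z(V)\setminus Z(U_\nu))\cap\mathcal N_{U_\nu}(k(\nu,s),\gamma)$. By Proposition \ref{crit}, $\lim_s\limsup_\nu\mathbf 1_{\mathcal B_{\nu,s}}=0$ almost everywhere. Hence $\lim_s\limsup_\nu|\mathcal B_{\nu,s}|=0$. By \eqref{meas}, $\limsup_\nu|Z(V)\setminus Z(U_\nu)|\le C\sqrt\gamma$. Let $\gamma\to0$ and use Lemma \ref{usc}(1).
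\end{proof}

Let $E$ be regular, and take $x_*=0$ and $\zeta_*=z(0)$. By (R1) and \eqref{small}, $(V,E)$ is $(K,\eta)$-flat at every large scale $s$, with $K$ fixed and $\eta>0$ arbitrary. At a fixed scale, flatness with constants $(2K,2\eta)$ persists under $C^{1+\eps}$-small perturbations. Lemma \ref{stab} with $k(\nu,s)=s$ completes the proof.\qed

\subsection{Proof of Theorem \ref{T1}}
By Lemma \ref{usc}(2), only energies in $Z$ need attention. We drop the index $k$ from $p,q,\delta$.

(1) Let $E$ be regular. We obtain $\hat P_k(x)$ from \eqref{var} with
\[
v_j=V(x+jp/q)-V(x+j\alpha)=-(j\delta/q)V'(x+j\alpha)+O(q^{-1-\eps}).
\]
The matrices $\nn_j$ are bounded, so $\sum_{j<q}\|v_j\nn_j\|=O(1)$. Summation by parts and (R2) give, uniformly in $x$,
\begin{equation}\label{rat}
\max_{n\le q}\Big\|\sum_{j<n}v_j\nn_j(x)\Big\|=O(2^{-\eps k/20}).
\end{equation}
By Lemma \ref{prod}, $\|\hat P_k-P_k\|_\infty=O(2^{-\eps k/20})$. By (R3), $E\in S_k$ for all large $k$.

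(2) Let $E$ be as in Proposition \ref{kot}. We claim that the oscillation of $\tr\hat P_k$ on $\T$ tends to $0$, and that $\limsup|\tr\hat P_k(0)|\le2$. It is enough to check this along the subsequences given by Lemma \ref{typ}. For $|y-x_*|\le1/q$, put
\[
v_j=V(y+jp/q)-V(x_*+j\alpha)=(y-x_*-j\delta/q)V'(x_*+j\alpha)+O(\rho_k(x_*+j\alpha)).
\]
By Lemma \ref{typ}(1),(2) and summation by parts, $\sum_{j<q}\|v_j\nn_j(x_*)\|=O(1)$ and the partial sums of $v_j\nn_j(x_*)$ are $o(1)$. So $\hat P_k(y)=P_k(x_*)(I+o(1))$, uniformly in $y$. The claim follows from Lemma \ref{typ}(3), because $\tr\hat P_k$ has period $1/q$.

Fix a small $\gamma>0$. By the claim, for large $k$ either $E\in S_k$ or $\big||\tr\hat P_k(0)|-2\big|\le\gamma$. Dominated convergence and Lemma \ref{level} give $\limsup|Z\setminus S_k|\le48\pi\sqrt\gamma$. Let $\gamma\to0$.\qed

\section{Optimality of the regularity}

Throughout this section $\alpha$ satisfies \eqref{arith}.

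\subsection{Averaging}
Let $V$ be smooth and $E$ regular, and put $J(x):=J_{z(x)}$. The $J(x)$-component of $\nn$ is
\[
\mu(x):=-\tfrac12\tr(\nn J(x))=\frac{|z(x)|^2}{2\im z(x)}.
\]
By invariance of $z$, the $J(x)$-component of $\nn_j(x)$ is $\mu(x+j\alpha)$. Write $\langle g\rangle:=\int g\mu\,dx$. Since $z(x+\alpha)=E-V(x)-1/z(x)$, we have $2\mu(x+\alpha)\ge\im z(x+\alpha)=1/(2\mu(x))$. Hence $\mu(x)+\mu(x+\alpha)\ge1$, and so
\begin{equation}\label{low}
\langle1\rangle\ge\tfrac12,\qquad\langle\chi\rangle\ge\tfrac14\quad\text{if }\chi\ge0\text{ and }|\{\chi=1\}|\ge\tfrac34.
\end{equation}

\begin{Lemma}\label{aver}
For continuous $g:\T\to\R$, we have $\frac1n\sum_{j<n}g(x+j\alpha)\nn_j(x)\to\langle g\rangle J(x)$ uniformly in $x$.
\end{Lemma}

\begin{proof}
The $J(x)$-component converges by unique ergodicity. Let $\Sigma_n(x)$ be the other component of the sum. The numbers $\sigma_n:=\max_x|\Sigma_n(x)|_{z(x)}$ are subadditive, so it suffices to show that $\inf\sigma_n/n=0$.

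Fix $N$, and let $m\to\infty$ along indices with $\|\tr P_m\|_\infty\le2-\gamma$. Put $q=q_m$ and $P=P_m(x)$. By \eqref{small}, $G_j(x,x+i\delta_m)\to I$ uniformly for $j\le q$ and $i\le N$. Hence $A_{iq}(x)=P^i+o(1)$ and $\Sigma_q(x+i\delta_m)=\Sigma_q(x)+o(q)$. Also $Pz(x)=z(x+\delta_m)$, so $P=R+o(1)$ for some $R$ that fixes $z(x)$, and $|\tr R|\le2-\gamma/2$ for large $m$. By \eqref{perp},
\[
\Sigma_{Nq}(x)=\sum_{i<N}R^{-2i}\Sigma_q(x)+o(q)=O(q),
\]
with a constant independent of $N$. Thus $\inf\sigma_n/n=O(1/N)$.
\end{proof}

\subsection{One perturbation}

\begin{Lemma}\label{step}
Let $V$ and $\chi:\T\to[0,1]$ be smooth, with $|\{\chi=1\}|\ge3/4$. Let $a>0$, and let $Y\subset Z(V)$ be a Borel set. There are smooth potentials $U_k$ such that, as $k\to\infty$ in $\mathcal K$,
\begin{enumerate}
\item $\|U_k-V\|_\infty=O(1/q_k)$ and $\|U_k'-V'-a\chi\cos(2\pi q_k\,\cdot)\|_\infty\to0$;
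\item $|Z(U_k)\triangle Z(V)|\to0$;
\item $\limsup|Y\cap S_k(U_k)|\le\max(0,1-a/100)\,|Y|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $p/q=p_k/q_k$. For $t\in[0,2\pi]$ put
\[
W(x):=\frac1q\Big(t+\frac a{2\pi}\chi(x)\sin2\pi qx\Big).
\]
A superscript $W$ refers to the potential $V+W$. In Steps 1 and 2, $E$ is a regular energy of $V$, and all error terms are uniform in $t$ and in the phase.

\medskip
\noindent\textbf{Step 1: $Z$ is preserved.} Fix $s\ge1$ and put $Q:=q_{k+s}$. By \eqref{arith}, $Q=O(q)$. Let $n\le2Q$. The sequence $e^{2\pi iq(y+j\alpha)}=e^{2\pi i(qy+j\delta_k)}$ has bounded total variation for $j\le2Q$. So Lemma \ref{aver} and summation by parts give
\[
\sum_{j<n}W(y+j\alpha)\nn_j(y)=\frac1q\sum_{j<n}\theta(y+j\alpha)J(y)+o(1),\qquad\theta(x):=t\langle1\rangle+\frac{a\langle\chi\rangle}{2\pi}\sin2\pi qx.
\]
By \eqref{var} and Lemma \ref{prod},
\[
A_n^W(y)=A_n(y)\Gamma_n,\qquad\Gamma_n=\exp(\psi_nJ(y))+o(1),\quad\psi_n\in\R.
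\]
By \eqref{var}, the sequences $\Gamma_n^{\pm1}$ also have bounded total variation.

Take $x_*=0$ and $\zeta_*=z(0)$. For large $k$, (F2) holds at scale $k+s$ with $K$ independent of $s$, and (F4) holds with $\eta=o(1)$. Condition (F1) holds with such a $K$ because $W'=O(1)$ and $W''=O(q)$. For (F3), write
\[
\xi_n^W(y)=\sum_{j<n}(V'+W')(y+j\alpha)\,\Gamma_j^{-1}\nn_j(y)\Gamma_j.
\]
By \eqref{small} and summation by parts, $V'$ contributes $o(q)$. Next, $W'=a\chi\cos2\pi qx+O(1/q)$. By Lemma \ref{aver} and summation by parts, we may replace $\chi(y+j\alpha)\nn_j(y)$ by $\langle\chi\rangle J(y)$ at a cost $o(q)$. This matrix commutes with $\Gamma_j$ up to $o(1)$. Thus
\[
\xi_n^W(y)=a\langle\chi\rangle J(y)\sum_{j<n}\cos2\pi(qy+j\delta_k)+o(q).
\]
By \eqref{cf}, the last sum has modulus at most $q_{k+1}\le2^{1-s/2}Q$. So (F3) holds with any prescribed $\eta$ if $s$, and then $k$, is large. By Lemma \ref{stab}, $|Z(V+W)\triangle Z(V)|\to0$ for every choice of $t=t_k$.

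\medskip
\noindent\textbf{Step 2: a change of sign.} Let $0\le x\le1/q$. Apply \eqref{var} with
\[
v_j=V(x+jp/q)-V(x+j\alpha)+W(x+jp/q).
\]
The factor $\sin2\pi qx$ is constant along the rational orbit, and $\chi(x+jp/q)=\chi(x+j\alpha)+O(1/q)$. So \eqref{rat}, Lemma \ref{aver} and Lemma \ref{prod} give $\hat P^W_k(x)=P_k(x)\exp(\theta(x)J(x))+o(1)$. By \eqref{small} and (R1), $P_k(x)=\exp(\phi_kJ(0))+o(1)$ for some $\phi_k\in\R$ independent of $x$ and $t$. Therefore
\begin{equation}\label{sweep}
\hat P_k^W(x)=\exp\big((\phi_k+\theta(x))J(0)\big)+o(1).
\end{equation}

For a matrix $g$, let $\ell(g):=g_{21}-g_{12}$. Then $\ell(\exp(\psi J(0)))=\ell(J(0))\sin\psi$, and $\ell(J(0))\ge2$. By \eqref{low}, the oscillating term of $\theta$ has amplitude at least $a/(8\pi)>a/30$. So for large $k$, the function $\ell(\hat P_k^W)$ takes both signs whenever
\[
\operatorname{dist}(\phi_k+t\langle1\rangle,\pi\Z)\le a/30.
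\]
As $t$ runs over $[0,2\pi]$, the number $t\langle1\rangle$ covers an interval of length at least $\pi$. Hence this condition holds for a proportion at least $\min(1,a/100)$ of the values of $t$.

Let $Y_{k,t}$ be the set of $E\in Y$ for which $\ell(\hat P_k^W)$ takes both signs. By Fatou's lemma and Fubini's theorem, we can choose $t_k$ with $\liminf|Y_{k,t_k}|\ge\min(1,a/100)|Y|$.

\medskip
\noindent\textbf{Step 3: opening the gaps.} For $g\in\SL$,
\[
(\tr g)^2-4=(g_{11}-g_{22})^2+(g_{12}+g_{21})^2-\ell(g)^2.
\]
So, for any potential, if $E\in S_k$ and $\ell(\hat P_k)$ takes both signs, then $\hat P_k(x)=\pm I$ for some $x$. In that case $E$ is a multiple zero of $(\tr\hat P_k(x))^2-4$.

The discriminant of this polynomial in $E$ is itself a polynomial in the $q$ values of the potential. It does not vanish identically, since all gaps are open when those values are far apart. Hence, arbitrarily $C^2$-close to $V+W$, there is a trigonometric polynomial $U_k$ for which the discriminant is nonzero at $x=0$. It then vanishes at only finitely many $x$. So only finitely many energies of $S_k(U_k)$ exhibit a change of sign.

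A change of sign is an open condition on the potential, and $Z$ depends continuously on the potential by Theorem \ref{T3}. Taking $U_k$ close enough to $V+W$ for each $k$, we obtain (1)--(3).
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For a finite, possibly empty, set $F$ of indices, put
\[
Y_F(V):=Z(V)\cap\bigcap_{k\in F}S_k(V).
\]
By Lemma \ref{usc}(1),
\begin{equation}\label{uscF}
|Y_F(U)\setminus Y_F(V)|\to0\qquad\text{as }\|U-V\|_\infty\to0.
\end{equation}
Both constructions start from $V_0=0$, for which $Z=[-2,2]$.

\medskip
\noindent\emph{Proof of (2).} Given a smooth $V_{n-1}$ with $|Z(V_{n-1})|>3$, apply Lemma \ref{step} with $\chi=1$, $a=100$ and $Y=Z(V_{n-1})$. By interpolation, $U_k\to V_{n-1}$ in every $C^r$ with $r<1$. So we find $k_n\ge n$ and a smooth $V_n$, as close as we wish to $V_{n-1}$ in $C^{1-1/n}$, with
\[
|Z(V_n)|>3,\qquad|Y_{\{k_n\}}(V_n)|<2^{-n}.
\]
If the steps decrease fast enough, $V_n$ converges to some $V$ in every $C^r$ with $r<1$, and by \eqref{uscF} we keep $|Y_{\{k_n\}}(V)|<2^{-n}$ for all $n$. Also $|Z(V)|\ge\limsup|Z(V_n)|\ge3$. By Lemma \ref{usc}(2), $|S_{k_n}(V)|\to0$.

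\medskip
\noindent\emph{Proof of (1).} We superpose many small perturbations and truncate their sum. This is the classical device behind continuous functions whose lacunary Fourier coefficients are not summable.

We claim that for every smooth $V$, every $\sigma\in(0,1)$ and every $n$, there are a smooth $U$ and a finite set $F\subset[n,\infty)$ with
\begin{equation}\label{macro}
\|U-V\|_\infty<\sigma,\quad\|U'-V'\|_\infty<3\sigma,\quad|Z(U)\triangle Z(V)|<\sigma,\quad|Y_F(U)|<\sigma.
\end{equation}
Fix a smooth $\varphi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $M$ be large and $a:=\sigma/(2\sqrt M)$. Starting from $U^0=V$ and $F_0=\emptyset$, we construct $U^j$ and $F_j$ for $j\le M$ such that $f_j:=(U^j-V)'$ satisfies
\begin{equation}\label{micro}
\|f_j\|_\infty<3\sigma,\qquad\|f_j\|_{L^2}^2\le ja^2,\qquad|Y_{F_j}(U^j)|\le\Big(1-\frac a{100}\Big)^j|Z(V)|+\frac{j\sigma}{2M}.
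\end{equation}

Assume \eqref{micro} for some $j<M$, and put $\chi:=\varphi(f_j/\sigma)$. By Chebyshev's inequality, $|\{\chi=1\}|\ge3/4$. Apply Lemma \ref{step} to $U^j$, $\chi$, $a$ and $Y=Y_{F_j}(U^j)$. Set $U^{j+1}:=U_k$ and $F_{j+1}:=F_j\cup\{k\}$ for a large $k\ge n$ in $\mathcal K$. Then
\[
f_{j+1}=f_j+a\chi\cos2\pi q_kx+o(1).
\]
The first inequality in \eqref{micro} persists because $|f_j|\le2\sigma$ wherever $\chi\ne0$. The second persists because $\|f_{j+1}\|_{L^2}^2\to\|f_j\|_{L^2}^2+\frac12a^2\|\chi\|_{L^2}^2$. The third follows from Lemma \ref{step}(3) and \eqref{uscF}. We may also require that this step changes the potential by less than $\sigma/M$ in the uniform norm, and changes $Z$ by less than $\sigma/M$ in measure. Since $(1-a/100)^M\le e^{-\sigma\sqrt M/200}$, the pair $U=U^M$, $F=F_M$ satisfies \eqref{macro} when $M$ is large.

Now apply \eqref{macro} repeatedly, with $\sigma_n\to0$ fast enough. We obtain smooth potentials $V_n$ with $|Z(V_n)|>3$ that converge in $C^1$ to some $V$. We also obtain finite sets $F^{(n)}\subset[n,\infty)$ for which, by \eqref{uscF}, $|Y_{F^{(n)}}(V)|<\sigma_n$. As before, $|Z(V)|\ge3$. For each $m$, the set $Z\cap\bigcap_{k\ge m}S_k$ lies in $Y_{F^{(n)}}(V)$ for all $n\ge m$, so it is null. With Lemma \ref{usc}(2), this shows that almost every $E$ lies outside infinitely many $S_k$.\qed

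\appendix
\section{List of notation}

\begin{itemize}
\item $S_k$ is the intersection spectrum at frequency $p_k/q_k$, and $Z$ is the zero set of the Lyapunov exponent.
\item $\delta_k=q_k\alpha-p_k$. The matrices $P_k$ and $\hat P_k$ are the $q_k$-step transfer matrices at frequencies $\alpha$ and $p_k/q_k$.
\item $|\cdot|_z$ and $J_z$ are the matrix norm and the generator of rotations attached to $z\in\HH$.
\item $G_n(x,y)$ is the distortion of a chord, $\xi_n$ is its infinitesimal version, and $\nn_j$ is the response to a change of the potential at site $j$.
\item $\mathcal N_V(k_0,\gamma)$ is the set of nonresonant energies, with margins $\kappa_k$.
\item $z_k$ is the fixed point of $P_k$, and $\eta_k$ is the distortion at scale $k$, defined in \eqref{eta}.
\item (F1)--(F4) define flatness, and (R1)--(R3) define regular energies.
\end{itemize}

\begin{thebibliography}{CGYZ}

\bibitem[AF]{AF} F. Argentieri and B. Fayad, \emph{Reducibility without KAM}, arXiv:2305.16977.

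\bibitem[Av]{Av} A. Avila, \emph{On the Kotani--Last and Schr\"odinger conjectures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[AD]{AD} A. Avila and D. Damanik, \emph{Generic singular spectrum for ergodic Schr\"odinger operators}, Duke Math. J. 130 (2005).

\bibitem[AFK]{AFK} A. Avila, B. Fayad and R. Krikorian, \emph{A KAM scheme for $\SL$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. 21 (2011).

\bibitem[AK1]{AK1} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).

\bibitem[AK2]{AK2} A. Avila and R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015).

\bibitem[AMS]{AMS} J. Avron, P. van Mouche and B. Simon, \emph{On the measure of the spectrum for the almost Mathieu operator}, Comm. Math. Phys. 132 (1990).

\bibitem[CGYZ]{CGYZ} H. Cheng, L. Ge, J. You and Q. Zhou, \emph{Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications}, Adv. Math. 409 (2022).

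\bibitem[DS]{DS} P. Deift and B. Simon, \emph{Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension}, Comm. Math. Phys. 90 (1983).

\bibitem[FK]{FK} B. Fayad and R. Krikorian, \emph{Rigidity results for quasiperiodic $\SL$-cocycles}, J. Mod. Dyn. 3 (2009).

\bibitem[JM]{JM} S. Jitomirskaya and C. A. Marx, \emph{Analytic quasi-periodic Schr\"odinger operators and rational frequency approximants}, Geom. Funct. Anal. 22 (2012).

\bibitem[KO]{KO} Y. Katznelson and D. Ornstein, \emph{A new method for twist theorems}, J. Anal. Math. 60 (1993).

\bibitem[Ko]{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

\bibitem[La]{La} Y. Last, \emph{A relation between a.c. spectrum of ergodic Jacobi matrices and the spectra of periodic approximants}, Comm. Math. Phys. 151 (1993).

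\bibitem[LW]{LW} Y. Liu and L. Wang, \emph{Moser's twist theorem revisited}, arXiv preprint, 2025.

\bibitem[Sh]{Sh} M. Shamis, \emph{Some connections between almost periodic and periodic discrete Schr\"odinger operators with analytic potentials}, J. Spectr. Theory 1 (2011).

\bibitem[Si]{Si} B. Simon, \emph{Kotani theory for one-dimensional stochastic Jacobi matrices}, Comm. Math. Phys. 89 (1983).

\bibitem[Te]{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem[Zh]{Zh} X. Zhao, \emph{On Last's intersection spectrum conjecture}, Nonlinearity 32 (2019).

\end{thebibliography}

\end{document}
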